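\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Weinstein--Moser Theorem by Minimization]
{The Generalized Weinstein--Moser Theorem by Finite-Dimensional Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short, elementary proof of the theorem of Ginzburg and G\"urel
that all low energy levels near a Morse--Bott symplectic minimum carry
contractible periodic orbits of bounded period. The orbit is found by
minimizing an explicit function on the product of the energy level and a
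compact interval: the symplectic area enclosed by an arc of the flow and its
chord, plus the squared length of the chord. The argument needs no
cohomological assumptions, and it applies to every closed Morse--Bott minimum
that is not coisotropic. In particular, it covers twisted geodesic flows with
an arbitrary non-zero magnetic field.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

In the 1970s, Weinstein \cite{We2} and Moser \cite{Mo} showed that a
Hamiltonian flow has periodic orbits on each energy level close to a
non-degenerate minimum point. The motion of a slow charge in a magnetic field
raises the same question for a minimum attained along a submanifold. For
symplectic submanifolds, Ginzburg and G\"urel \cite{GG} answered it under
certain cohomological conditions, using Floer homology and Sturm theory.

Here we prove their theorem by minimizing a smooth function on a compact
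finite-dimensional manifold with boundary. Besides linear algebra and
calculus, the proof uses only the existence of Darboux charts and of
geodesically convex balls.

\subsection{The generalized Weinstein--Moser theorem}

Let $(P,\omega)$ be a symplectic manifold, and let $K\colon P\to\R$ be a
smooth function whose minimum $K=0$ is attained along a closed submanifold
$M$ of positive codimension. We always assume that $M$ is \emph{Morse--Bott
non-degenerate}: for each $x\in M$, the kernel of the Hessian $d^2K_x$ is
$T_xM$.

The linearization of the Hamiltonian vector field at $x\in M$ has purely
imaginary eigenvalues. Let $\nu(x)$ be the largest of their absolute values,
and put $\nu_{\max}=\max_M\nu$. This number is positive exactly when $M$ is
\emph{not coisotropic}, that is, when $(T_xM)^\omega\not\subset T_xM$ for at
least one $x\in M$. (These facts are checked in Section~\ref{sec:la}.)

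\begin{Theorem}
\label{thm:main}
Suppose that $M$ is symplectic or, more generally, not coisotropic. Then, for
all sufficiently small $r>0$, the Hamiltonian flow of $K$ has a non-constant
periodic orbit on the level $K=r^2$ which is contractible in $P$. As $r\to0$,
the periods of these orbits tend to $2\pi/\nu_{\max}$, and the orbits
accumulate only at points $x\in M$ with $\nu(x)=\nu_{\max}$.
\end{Theorem}

\begin{Remark}
Theorem 1.1 of \cite{GG} gives contractible orbits of bounded period on all
low levels when $M$ is symplectic and either (i) $M$ is spherically rational
and $c_1(TP)=0$, or (ii) $c_1(TP)$ is a non-zero multiple of $[\omega]$. It
is therefore contained in Theorem~\ref{thm:main}. Like that result,
Theorem~\ref{thm:main} gives one orbit on each level and says nothing about
multiplicity.
\end{Remark}

\subsection{Twisted geodesic flows}

Let $\sigma$ be a closed $2$-form on a closed Riemannian manifold $M$. The
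twisted geodesic flow is the Hamiltonian flow of the kinetic energy $K$ on
$T^*M$, where the pull-back of $\sigma$ is added to the standard symplectic
form. The zero section is a Morse--Bott minimum of $K$. Having half the
dimension of $T^*M$, it is coisotropic only if it is Lagrangian, that is,
only if $\sigma\equiv0$. Thus Theorem~\ref{thm:main} also gives a new proof
of the following recent result.

\begin{Theorem}[Assenza--Benedetti--Macarini, \cite{ABM}]
\label{thm:magn}
If $\sigma\not\equiv0$, the twisted geodesic flow has contractible periodic
orbits of uniformly bounded period on all sufficiently low positive energy
levels.
\end{Theorem}

\subsection{Related results}

For symplectic $M$, periodic orbits on all low levels were first found under
restrictions on the eigenvalues of the linearized flow, which also yield
multiplicity bounds; see \cite{Gi,GK1,Ke}. Without such restrictions,
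Ginzburg and Kerman \cite{GK2} found orbits on a sequence of levels
approaching $M$. The proof in \cite{GG} uses Floer homology to produce orbits
of bounded index on a dense set of levels, and then bounds the period in
terms of the index. Usher \cite{Us} refined the Floer theoretic part and
removed the rationality assumption from (i). We do not know of an earlier
proof of the theorem of \cite{GG} that avoids Floer theory, or of an earlier
treatment of general non-coisotropic minima.

For twisted geodesic flows there is also a Lagrangian approach, which
combines a minimax on the loop space with an index estimate coming from
magnetic curvature. Assenza \cite{As} used it for nowhere vanishing $\sigma$.
It was extended to all $\sigma\not\equiv0$ in \cite{ABM}, where the orbits
are moreover located near the maximum of the field strength.

Several ingredients of our proof have earlier sources. The area of an arc of
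the flow closed up by a short chord is a version of Poincar\'e's generating
function, cf.\ \cite{We1}. Ginzburg \cite{Gi} used such a function to find
closed orbits of perturbed circle fibrations. Rescaling near $M$ to reach the
linearized flow is standard; see \cite{GK1,GK2,Ke}. Bifurcation from the
linear orbits of least period is used in \cite{BBS}, when these orbits form a
manifold. The idea of locating an orbit by a sharp upper bound on its action
appears in \cite{ABM}. Finally, adding a quadratic penalty to turn a saddle
point into a minimum is the augmented Lagrangian device of optimization
theory, \cite{He}. What is new here, as far as we know, is that the penalized
area can simply be minimized over the energy level, and that its minimum
points are exactly closed orbits.

\subsection{Outline of the proof and organization of the paper}

Let $\varphi^t$ be the flow of $K$, normalized so that $\nu_{\max}=1$. For
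$p$ near $M$, close up the arc $\varphi^t(p)$, $0\le t\le\tau$, by a geodesic
chord of a suitable metric, and set
\[
F(p,\tau)=(\text{symplectic area of this loop})
+\dist\big(p,\varphi^\tau(p)\big)^2 .
\]
We minimize $F$ over $K(p)=r^2$ and $\pi\le\tau\le3\pi$. For the linearized
flow, the minimum is attained exactly on the circles of frequency one, at
$\tau=2\pi$. Hence, for small $r$, a minimum point of $F$ has $\tau$ close to
$2\pi$ and is a critical point on the level. Since energy is conserved, only
the chord contributes to the derivative of $F$ along the level. A linear
calculation shows that this contribution cannot vanish unless the chord has
length zero.

Section~\ref{sec:linear} contains the two facts that we need about the
linearized flow. In Section~\ref{sec:F} we define $F$ and compare it with its
linear model. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{The linearized flow}
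\label{sec:linear}

\subsection{Linear algebra and conventions}
\label{sec:la}

The Hamiltonian vector field $X$ is defined by $i_X\omega=-dK$, so that
$\omega(\xi,X)=dK(\xi)$. Fix $x\in M$, and let $A\colon T_xP\to T_xP$ be the
linearization of $X$ at $x$. Write $\la\xi,v\ra=d^2K_x(\xi,v)$ and
$\|v\|^2=\la v,v\ra$. This form descends to a Euclidean inner product on
$N=T_xP/T_xM$, and
\begin{equation}
\label{eq:A}
\omega(\xi,Av)=\la\xi,v\ra .
\end{equation}
It follows that $\ker A=T_xM$ and $\im A=(T_xM)^\omega$.

The form $\la A\xi,v\ra=\omega(A\xi,Av)$ is antisymmetric. Hence $A$ induces
a skew-symmetric operator on $N$, which we also denote by $A$, and there is
an $A$-invariant orthogonal decomposition
\[
N=\bigoplus_{s\ge0}N_s,\qquad N_s=\ker(A^2+s^2),
\]
with finitely many non-zero terms. For $v\in T_xP$, we denote by $v_s\in N_s$
the components of its class in $N$. The largest $s$ with $N_s\neq0$ is
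$\nu(x)$. It equals the norm of $A$ on $N$, so it is continuous in $x$. It
vanishes if and only if $\im A\subset T_xM$, that is, if and only if $T_xM$
is coisotropic.

Under the hypothesis of Theorem~\ref{thm:main} we thus have $\nu_{\max}>0$.
Dividing $K$ by a positive constant only rescales time and energy, so we
assume from now on that
\[
\nu_{\max}=1 .
\]
Then only frequencies $s\in[0,1]$ occur.

As $x$ varies, $A$ maps the normal bundle of $M$ isomorphically onto the
subbundle $(TM)^\omega$ of $TP|_M$. We can therefore fix a Riemannian metric
$g$ on $P$, with norm $|\cdot|$, such that at every point of $M$
\begin{equation}
\label{eq:g}
g(A\xi,Av)=\la\xi,v\ra .
\end{equation}

On $N_s$ we have $e^{tA}+e^{-tA}=2\cos(st)\,I$. Consequently, on $N_s$,
\begin{equation}
\label{eq:blocks}
\tfrac12\big(I+e^{\tau A}\big)=\cos(s\tau/2)\,e^{\tau A/2}
\quad\text{and}\quad
\int_0^\tau e^{tA}\,dt=\ell(s,\tau)\,e^{\tau A/2},
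\end{equation}
where $\ell(s,\tau)=2\sin(s\tau/2)/s$ for $s>0$ and $\ell(0,\tau)=\tau$.
Since $\sin u\ge 2u/\pi$ on $[0,\pi/2]$,
\begin{equation}
\label{eq:ell}
\ell(s,\tau)\ge 2\tau/\pi\ge2
\quad\text{whenever $\tau\ge\pi$ and $s\tau\le\pi$.}
\end{equation}

\subsection{The linear model}

For $v\in T_xP$, close up the arc $e^{tA}v$, $0\le t\le\tau$, by the straight
segment from $e^{\tau A}v$ to $v$. Let $F_x(v,\tau)$ be the symplectic area of
this loop in $(T_xP,\omega_x)$ plus $|e^{\tau A}v-v|^2$.

\begin{Proposition}
\label{prop:min}
Let $\|v\|^2=2$ and $\tau\in[\pi,3\pi]$. Then $F_x(v,\tau)\ge2\pi$, with
equality if and only if $\tau=2\pi$ and the class of $v$ lies in $N_1$.
\end{Proposition}

The second fact concerns the expression
\[
B_w(\xi,\eta)=\tfrac12\,\omega(w,\xi+\eta)+2g(w,\eta-\xi),
\qquad w,\xi,\eta\in T_xP .
\]
It will arise as the contribution to $dF$ of a short chord in the direction
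$w$ whose end-points move with velocities $\xi$ and $\eta$.

\begin{Proposition}
\label{prop:close}
Let $v\in T_xP$ represent a non-zero class in $N_1$, and let $w\in T_xP$
satisfy
\begin{itemize}
\item[(a)] $B_w(\xi,e^{2\pi A}\xi)=0$ for all $\xi\in T_xP$ with
$\la\xi,v\ra=0$, and
\item[(b)] $B_w(0,Av)=0$.
\end{itemize}
Then $w=0$.
\end{Proposition}

\subsection{Proofs of Propositions \ref{prop:min} and \ref{prop:close}}

\begin{proof}[Proof of Proposition \ref{prop:min}]
The primitive $\frac12\omega(z-v,dz)$ of $\omega_x$ vanishes along the closing
segment. So, by \eqref{eq:A}, the area of the loop is
\[
\frac12\int_0^\tau\la e^{tA}v-v,e^{tA}v\ra\,dt
=\frac12\sum_s\|v_s\|^2\int_0^\tau(1-\cos st)\,dt .
\]
Next, $e^{\tau A}v-v=A\int_0^\tau e^{tA}v\,dt$. By \eqref{eq:g} and
\eqref{eq:blocks}, this vector has squared length
$\sum_s\ell(s,\tau)^2\|v_s\|^2$. Hence
\[
F_x(v,\tau)=\sum_s\frac{\|v_s\|^2}{2}\,f(s,\tau),\qquad
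f(s,\tau)=\int_0^\tau(1-\cos st)\,dt+2\ell(s,\tau)^2 .
\]
The weights $\|v_s\|^2/2$ add up to one, and $f(1,2\pi)=2\pi$. It remains to
show that $f>2\pi$ at all other points of $[0,1]\times[\pi,3\pi]$.

Put $\alpha=s\tau$. If $\alpha\le\pi$, then $f\ge8>2\pi$ by \eqref{eq:ell}.
If $\alpha>\pi$, then
\[
f(s,\tau)=\frac{\alpha-\sin\alpha}{s}+\frac{4(1-\cos\alpha)}{s^2}
\ \ge\ 2\pi+\int_{2\pi}^\alpha(1-\cos t)\,dt+4(1-\cos\alpha),
\]
and the inequality is strict unless $s=1$. The right-hand side equals $2\pi$
for $\alpha=2\pi$ and exceeds $2\pi$ for $\alpha>2\pi$. For
$\pi<\alpha<2\pi$, we have $1-\cos t\le1-\cos\alpha$ on $[\alpha,2\pi]$, so
the right-hand side is at least $2\pi+(4-\pi)(1-\cos\alpha)>2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:close}]
For $\xi\in T_xM$, condition (a) reads $\omega(w,\xi)=0$. Thus
$w\in(T_xM)^\omega$, and $w=Ay$ for some $y\in T_xP$. By \eqref{eq:A} and
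\eqref{eq:g}, we have for every $\xi$
\[
B_w(\xi,e^{2\pi A}\xi)=\la y,D\xi\ra,
\qquad\text{where}\quad
D=2\int_0^{2\pi}e^{tA}\,dt-\tfrac12\big(I+e^{2\pi A}\big).
\]
By \eqref{eq:blocks}, the operator $D$ acts on $N_s$ as
$\big(2\ell(s,2\pi)-\cos\pi s\big)e^{\pi A}$. The scalar factor is positive.
For $s\le1/2$ this follows from \eqref{eq:ell}, and for $1/2<s\le1$ we have
$\ell(s,2\pi)\ge0>\cos\pi s$.

Thus $D$ is invertible on each $N_s$, and $D=-I$ on $N_1$. Hence $D$ maps the
orthogonal complement of $v$ in $N$ onto itself. By (a), the class of $y$ is
orthogonal to this complement, so $w=\mu Av$ for some $\mu\in\R$. Now (b)
gives $0=B_w(0,Av)=2\mu\|v\|^2$, and therefore $w=0$.
\end{proof}

\section{The penalized area}
\label{sec:F}

\subsection{Definition and first variation}

Since $M$ is compact, there is $\rho>0$ such that the open $g$-balls of radius
$\rho$ centered on $M$ are geodesically convex. Any two points of such a ball
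are joined by a unique shortest geodesic, which lies in the ball and depends
smoothly on its end-points. The flow fixes $M$ pointwise. Hence $M$ has an
open neighborhood $U$ such that, for each $p\in U$, the arc $\varphi^t(p)$,
$0\le t\le3\pi$, is defined and lies in one of these balls.

For $(p,\tau)\in U\times[\pi,3\pi]$, put $q=\varphi^\tau(p)$ and let
$c\colon[0,1]\to P$ be the shortest geodesic from $p$ to $q$. Let $\Gamma$ be
the loop that follows the flow from $p$ for time $\tau$ and returns along $c$.
Set
\[
F(p,\tau)=\int_\Gamma\lambda+\dist(p,q)^2,
\]
where $\lambda$ is a primitive of $\omega$ on one of the balls containing
$\Gamma$. The intersection of two such balls is convex, hence contractible, so
the integral depends neither on the ball nor on $\lambda$. Thus $F$ is a
well-defined smooth function on $U\times[\pi,3\pi]$.

Let us vary $(p,\tau)$ with velocity $(\xi,\theta)$, where $dK(\xi)=0$. Then
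$q$ moves with velocity
\[
\eta=d\varphi^\tau(\xi)+\theta X(q).
\]
The derivative of $\int_\Gamma\lambda$ is the integral of
$\omega(Y,\dot\Gamma)$ over the loop, where $Y$ is the variation field. Along
the arc of the flow, the integrand is a multiple of $\omega(Y,X)=dK(Y)$, and
$dK(Y)=dK(\xi)=0$ by conservation of energy. Only the chord remains, and it is
traversed backwards. Adding the first variation of the squared distance, we
obtain
\begin{equation}
\label{eq:dF}
dF(\xi,\theta)=\int_0^1\omega\big(\dot c(u),Y(u)\big)\,du
+2g\big(\dot c(1),\eta\big)-2g\big(\dot c(0),\xi\big).
\end{equation}
Here $Y(u)$ is the derivative of $c(u)$ with respect to the end-points $(p,q)$
in the direction $(\xi,\eta)$.

\subsection{Comparison with the linear model}
\label{sec:limit}

Fix $x\in M$. We identify a neighborhood of $x$ with a neighborhood of the
origin in $(T_xP,\omega_x)$ by a Darboux chart whose differential at $x$ is
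the identity. Consider sequences $r_k>0$, $x_k\in M$, $p_k\in U$ and
$\tau_k\in[\pi,3\pi]$ such that
\begin{equation}
\label{eq:seq}
r_k\to0,\qquad x_k\to x,\qquad \frac{p_k-x_k}{r_k}\to v,\qquad\tau_k\to\tau,
\end{equation}
and put $q_k=\varphi^{\tau_k}(p_k)$. The points $x_k$ are fixed by the flow,
and $K$, $dK$ and $X$ vanish at them. Taylor's formula at $x_k$ therefore gives
\begin{gather}
\frac{K(p_k)}{r_k^2}\to\frac{\|v\|^2}{2},\qquad
\frac{dK_{p_k}}{r_k}\to\la v,\cdot\,\ra,
\label{eq:K}\\
\frac{\varphi^t(p_k)-x_k}{r_k}\to e^{tA}v,\qquad
\frac{X(\varphi^t(p_k))}{r_k}\to Ae^{tA}v,\qquad
d\varphi^t_{p_k}\to e^{tA},
\label{eq:flow}
\end{gather}
uniformly for $t$ in any bounded interval.

\begin{Proposition}
\label{prop:limit}
In this situation, the following hold.
\begin{itemize}
\item[(a)] $F(p_k,\tau_k)/r_k^2\to F_x(v,\tau)$.
\item[(b)] Suppose that $q_k\ne p_k$ and $(q_k-p_k)/|q_k-p_k|\to w$, where
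$|\cdot|$ is the norm of $T_xP$. Let $\xi_k\in\ker dK_{p_k}$ and
$\theta_k\in\R$ be such that $\xi_k\to\xi$ and
$d\varphi^{\tau_k}(\xi_k)+\theta_kX(q_k)\to\eta$. Then
\[
\frac{dF_{(p_k,\tau_k)}(\xi_k,\theta_k)}{|q_k-p_k|}\to B_w(\xi,\eta).
\]
\end{itemize}
\end{Proposition}

In (b), the numbers $\theta_k$ may be unbounded, and the gap $|q_k-p_k|$ may
tend to zero arbitrarily fast compared with $r_k$.

\begin{proof}
In the chart, geodesics satisfy $\ddot c=O(|\dot c|^2)$. Hence, for $p$ and
$q$ near $x$, the chord from $p$ to $q$ satisfies, uniformly in $u\in[0,1]$,
\begin{equation}
\label{eq:chord}
\dot c(u)=q-p+O(|q-p|^2),\qquad c(u)=(1-u)p+uq+O(|q-p|^2).
\end{equation}

(a) Apply the map $z\mapsto(z-x_k)/r_k$ to the loop associated with
$(p_k,\tau_k)$. This divides its symplectic area by $r_k^2$. By
\eqref{eq:flow} and \eqref{eq:chord}, the two pieces of the rescaled loop
converge in $C^1$ to the two pieces of the loop defining $F_x(v,\tau)$, so the
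areas converge. Likewise, $\dist(p_k,q_k)/r_k\to|e^{\tau A}v-v|$.

(b) Let $c_k$ be the chord from $p_k$ to $q_k$ and $Y_k$ its variation field.
By \eqref{eq:chord}, $\dot c_k(u)/|q_k-p_k|\to w$ uniformly. The point $c(u)$
is a smooth function of $(u,p,q)$. By \eqref{eq:chord}, its derivative in
$(p,q)$ at $p=q=x$ is $(\xi,\eta)\mapsto(1-u)\xi+u\eta$. Hence
$Y_k(u)\to(1-u)\xi+u\eta$ uniformly. Dividing \eqref{eq:dF} by $|q_k-p_k|$ and
passing to the limit, we get
$\frac12\omega(w,\xi+\eta)+2g(w,\eta-\xi)=B_w(\xi,\eta)$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}

By the Morse--Bott condition, $M$ has a compact tubular neighborhood
$W\subset U$, with projection $\pr\colon W\to M$, on which
\begin{equation}
\label{eq:MB}
K(p)\ge\delta\cdot\dist\big(p,\pr(p)\big)^2
\end{equation}
for some $\delta>0$. For small $r>0$, the set $S_r=\{p\in W\mid K(p)=r^2\}$ is
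compact, non-empty and contained in the interior of $W$. Let $(p_r,\tau_r)$ be
a minimum point of $F$ on $S_r\times[\pi,3\pi]$.

We will show that every sequence $r_k\to0$ has a subsequence along which the
minimum points $(p_k,\tau_k)=(p_{r_k},\tau_{r_k})$ satisfy
\[
\tau_k\to2\pi,\qquad p_k\to x\in M\ \text{ with }\nu(x)=1,\qquad
dK_{p_k}\neq0,\qquad\varphi^{\tau_k}(p_k)=p_k .
\]
This implies the theorem. Indeed, it follows that for all small $r$ the orbit
of $p_r$ is non-constant and $\tau_r$-periodic, that $\tau_r\to2\pi$, and that
the orbits accumulate only where $\nu=1$. Each of these orbits lies in a ball
and is therefore contractible.

\subsubsection{Locating the minimum}
Choose $x_*\in M$ with $\nu(x_*)=1$, and choose $v_*\in T_{x_*}P$ with
$\|v_*\|^2=2$ whose class lies in $N_1$. In a Darboux chart at $x_*$ we have
$K(tv_*)=t^2+O(t^3)$. So $S_r$ contains a point $t(r)v_*$ with $t(r)/r\to1$.
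By Propositions \ref{prop:limit}(a) and~\ref{prop:min},
\begin{equation}
\label{eq:upper}
\limsup_{r\to0}\frac{F(p_r,\tau_r)}{r^2}
\le\lim_{r\to0}\frac{F\big(t(r)v_*,2\pi\big)}{r^2}
=F_{x_*}(v_*,2\pi)=2\pi .
\end{equation}

Now let $r_k\to0$, and put $x_k=\pr(p_k)$. By \eqref{eq:MB} and the compactness
of $M$, we may pass to a subsequence for which \eqref{eq:seq} holds with some
$x$, $v$ and $\tau$. Then $\|v\|^2=2$ by \eqref{eq:K}, and
$F_x(v,\tau)\le2\pi$ by \eqref{eq:upper} and Proposition~\ref{prop:limit}(a).
By Proposition~\ref{prop:min}, we have $\tau=2\pi$ and the class of $v$ lies in
$N_1$. In particular, $\nu(x)=1$.

Thus, for large $k$, the number $\tau_k$ is an interior point of $[\pi,3\pi]$,
and $dK_{p_k}\ne0$ by \eqref{eq:K}. Since $(p_k,\tau_k)$ is a minimum point,
\begin{equation}
\label{eq:crit}
dF_{(p_k,\tau_k)}=0\quad\text{on}\quad\ker dK_{p_k}\times\R .
\end{equation}

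\subsubsection{The minimizing arc is closed}
Suppose that $q_k=\varphi^{\tau_k}(p_k)$ differs from $p_k$ for infinitely many
$k$. Along a further subsequence, $(q_k-p_k)/|q_k-p_k|$ converges to a unit
vector $w\in T_xP$. We apply Proposition~\ref{prop:limit}(b) and
\eqref{eq:crit} to two variations.

First, given $\xi\in T_xP$ with $\la\xi,v\ra=0$, take
\[
\xi_k=\xi-\frac{dK_{p_k}(\xi)}{dK_{p_k}(v)}\,v\in\ker dK_{p_k},
\qquad\theta_k=0 .
\]
Then $\xi_k\to\xi$ by \eqref{eq:K}, and
$d\varphi^{\tau_k}(\xi_k)\to e^{2\pi A}\xi$ by \eqref{eq:flow}. Hence
$B_w(\xi,e^{2\pi A}\xi)=0$.

Second, take $\xi_k=0$ and $\theta_k=1/r_k$. By \eqref{eq:flow},
$\theta_kX(q_k)\to Ae^{2\pi A}v$. This limit equals $Av$, because $e^{2\pi A}v$
and $v$ have the same class in $N$. Hence $B_w(0,Av)=0$.

By Proposition~\ref{prop:close}, $w=0$, which contradicts $|w|=1$. Therefore
$\varphi^{\tau_k}(p_k)=p_k$ for all large $k$, and Theorem~\ref{thm:main} is
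proved. \qed

\subsection{Concluding remarks}

\subsubsection{The role of the hypothesis on $M$}
If $M$ is coisotropic, there are no periodic orbits of bounded period on the
sets $S_r$ as $r\to0$. Indeed, an orbit of period at most $T$ also has a period
in $[T,2T]$. By \eqref{eq:K} and \eqref{eq:flow}, a sequence of such orbits
with $r_k\to0$ would produce $v\notin T_xM$ and $\tau\in[T,2T]$ with
$e^{\tau A}v=v$. But now $\im A\subset\ker A$, so
$e^{\tau A}v-v=\tau Av\neq0$. Thus the low levels near a closed Morse--Bott
minimum carry periodic orbits of bounded period if and only if the minimum is
not coisotropic.

\subsubsection{Local maxima of the frequency}
The argument can be localized, and then $M$ need not be compact. Let
$V\subset M$ be open with compact closure. Suppose that the maximum of $\nu$
over $\bar V$ is positive and is not attained on $\partial V$. Normalize this
maximum to be one, make the constructions above near $\bar V$, and minimize $F$
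over $\big(S_r\cap\pr^{-1}(\bar V)\big)\times[\pi,3\pi]$. The limit point
$x\in\bar V$ again has $\nu(x)=1$, so it lies in $V$. Hence \eqref{eq:crit}
still holds, and the rest of the proof is unchanged. We obtain a periodic orbit
over $V$ on every low level. For twisted geodesic flows, this localization is
due to \cite{ABM}.

\end{document}
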